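\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Uniform hyperbolicity from Borel level structures]{Uniform hyperbolicity of varieties supporting a variation of Hodge structures with Borel level structures}
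\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ carry an integral local system of rank $r$ underlying a polarized variation of Hodge structures whose period map has discrete fibres, and let $X_0(n)$ be the cover parametrizing full flags modulo $n$. We show that for every integer $n\geq n_0$, all positive-dimensional subvarieties of $X_0(n)$ are of general type and have volume at least $c\,n^\kappa$. The positive constants $n_0,c,\kappa$ depend only on $r$, and not on $X$. The same holds for the covers with full level structure. The main step is an Arakelov inequality without boundary term. To prove it, we bound the Hodge-theoretic height of holomorphic discs meeting the boundary arbitrarily, and we turn this bound into positivity of the canonical bundle by a variational argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

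\subsection{Main results}
Let $\cL_\bZ$ be a torsion-free $\bZ$-local system of rank $r$ on a complex algebraic variety $X$. Suppose that $\cL_\bC$ underlies a variation of complex polarized Hodge structures ($\bC$-VPHS) whose period map has discrete fibres. Let $X(n)\to X$ be the finite \'etale cover parametrizing bases of $\cL_\bZ/n\cL_\bZ$, and let $X_0(n)$ be its quotient by the group of upper triangular matrices. For an integral variety $Y$, write $\vol(Y)$ for the volume of the canonical bundle of a smooth projective model of $Y$.

Brunebarbe \cite[Theorem 1.1]{Bru20} proved that, for fixed $X$, the minimal volume of a subvariety of $X(p)$ tends to infinity with the prime $p$. His proof uses the boundedness of cycles in a fixed compactification of $X$, and the ramification of $X(p)$ at infinity. The exceptional primes therefore depend on $X$, and no rate of growth is obtained. The argument does not apply to $X_0(p)$, which can have unramified boundary components. Our main result removes these restrictions.

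\begin{theorem}\label{main}
For every $r$ there are constants $n_0,c,\kappa>0$, depending only on $r$, with the following property. For every $(X,\cL_\bZ)$ as above and every integer $n\geq n_0$, each positive-dimensional integral subvariety $Y$ of $X(n)$ or of $X_0(n)$ is of general type and satisfies
\[ \vol(Y)\geq c\cdot n^{\kappa}. \]
\end{theorem}

At prime level we can treat more covers.

\begin{cor}\label{lie}
Given $r$ and $v\geq0$, there is $p_0$ with the following property. Let $Y$ be a smooth connected variety of positive dimension with $\vol(Y)\leq v$. Suppose that $Y$ carries a torsion-free $\bZ$-local system of rank $r$ underlying a $\bC$-VPHS with generically immersive period map. Then for every prime $p\geq p_0$, the monodromy group modulo $p$ has a composition factor which is simple of Lie type in characteristic $p$.
\end{cor}

For locally symmetric varieties with full level structure, effective results of this kind go back to Nadel \cite{Nad}; see also \cite{HT,Bru20b,Cad}. For a fixed general variation, Deng \cite{Den} constructed a finite cover all of whose subvarieties are of general type. Torsion level covers of Hilbert modular varieties are studied in \cite{BT,Mem}. For abelian varieties over curves, uniform bounds on torsion are proved in \cite{LY,GG}. Theorem \ref{main} allows the base, its dimension and the variation to vary freely.

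The form of the statement is optimal in three respects (section \ref{examples}). The threshold must depend on $r$, the triangular group cannot be replaced by a larger parabolic subgroup, and the growth is no faster than polynomial. We do not determine the best exponent $\kappa$, nor whether the threshold for $X(n)$ alone can be made independent of $r$. We also do not treat non-solvable level structures, such as a single torsion point on an abelian variety of dimension at least two.

The proof has two parts, which we now describe.

\subsection{Arakelov inequalities without boundary}
Let $\bar Y$ be a connected projective manifold of dimension $m\geq1$, let $D$ be a simple normal crossing divisor, and put $Y=\bar Y-D$. Let $\cL_\bZ$ be a torsion-free $\bZ$-local system of rank $r$ on $Y$ underlying a $\bC$-VPHS with generically immersive period map, and let $\bar L$ be its Griffiths parabolic line bundle. We write $A\leq B$ if $B-A$ is pseudoeffective. Brunebarbe's Arakelov inequality \cite[Theorem 1.6]{Bru20} reads $\bar L\leq C\cdot(K_{\bar Y}+D)$. We remove $D$ under the following condition, in which lengths are measured by the Hodge norm of the Higgs field.
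\begin{itemize}
\item[$(A_R)$] For every $y\in Y$, the monodromies of the loops of length at most $R$ based at $y$ generate a virtually solvable group.
\end{itemize}
A Borel level-$n$ structure implies $(A_R)$ with $R$ of order $\log n$ (Lemma \ref{level}).

\begin{theorem}\label{arakelov}
There are constants $R_0,C,c,\kappa>0$, depending only on $r$, such that if $(A_R)$ holds for some $R\geq R_0$, then
\[ \bar L\leq C\cdot K_{\bar Y}\qquad\text{and}\qquad \vol(Y)\geq c\cdot\max(\bar L^m,e^{\kappa R}). \]
\end{theorem}

We never compare $D$ with $\bar L$. Instead we bound the area, and then the height, of holomorphic discs in $\bar Y$, however many times they meet $D$. The area bound combines bounded primitives, as in Gromov's K\"ahler hyperbolicity \cite{Gro}, with random partitions of embedded graphs. Such partitions were used for eigenvalue bounds in \cite{BLR}. The height bound uses a function on lattices in the spirit of Eskin--Margulis \cite{EM}, and a modified connection in the spirit of Goresky--Pardon \cite{GP}.

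\subsection{From discs to the canonical bundle}
Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\bD_t=\{|z|<t\}$, with $\bD=\bD_1$. Let $\av{u}_t$ be the mean of $u$ on the circle $|z|=t$. For a holomorphic disc $f$ and a $(1,1)$-form $\alpha$, define the height
\[ T_\alpha(f,t)=\int_{\bD_t}\log\frac{t^2}{|z|^2}\,f^*\alpha . \]
Jensen's formula reads $T_{dd^cu}(f,t)=\av{u\circ f}_t-u(f(0))$.

\begin{theorem}\label{criterion}
Let $M$ be a projective manifold of dimension $m$, let $D=\{s_D=0\}$ be a divisor, and let $\alpha_L$ be a smooth form representing a nef and big $\bQ$-divisor $L$. Let $\psi$ be a continuous function on $M-D$ such that $\psi-\epsilon\log|s_D|^2$ is bounded below for every $\epsilon>0$. Suppose that there are $t\in(0,1)$ and $H\geq0$ with
\begin{equation}\label{hyp}
T_{\alpha_L}(f,t)+\av{\psi\circ f}_t-\psi(f(0))\leq H
\end{equation}
for all holomorphic $f:\bD\to M$ with $f(0)\notin D$. Then $L\leq 5(2e/t^2)^me^{H+4}\cdot K_M$.
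\end{theorem}

The method comes from the proof of Kobayashi's ampleness conjecture in \cite{OAI}. One maximizes a functional on discs with an area penalty, and takes the trace of its Hessian along a frame which is unitary on the boundary. The method has been developed in \cite{Zha,LSWZ}, and Qin--Tian \cite{QT} proved that pseudo-Kobayashi hyperbolic projective varieties are of general type. We need a uniform inequality for a singular class, on manifolds which may contain rational curves, so we give a complete proof.

\section{Preliminaries in Hodge theory}

In sections 2 to 4, $(\bar Y,D,\cL_\bZ)$ is as in Theorem \ref{arakelov}. The letters $C,c$ and the constants implicit in $O(\cdot)$ are positive and depend only on $r$.

\subsection{The Griffiths line bundle}
Let $E=\bigoplus E^p$ be the Hodge decomposition, with its Hodge metric. The flat connection is $\nabla^u+\theta+\theta^*$. Here $\nabla^u$ is unitary and preserves each $E^p$, the Higgs field $\theta$ is nilpotent, and $d^{\nabla^u}\theta=0$. A gap in the Hodge numbers splits the variation, so after shifting the summands we may assume $0\leq p<r$. This changes neither $\theta$ nor the class of $\bar L$. The Griffiths line bundle $L=\bigotimes(\det E^p)^{\otimes p}$ has Chern form
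\[ \omega=\tfrac{i}{2\pi}\tr(\theta\wedge\theta^*). \]
Since $\theta$ is generically injective on tangent vectors, $m\leq r^2$.

Fix an integer $\nu=\nu(r)$ divisible by the order of every root of unity of degree at most $r$ over $\bQ$. The monodromies around $D$ are quasi-unipotent, so $\nu\bar L$ is an integral class. The class $\bar L$ is nef and big, and $\omega$ extends to a closed positive current in this class \cite[\S2.3--2.4]{Bru20}. If $\alpha_L$ is a smooth representative, the norm estimates of \cite{Sch,CKS} give
\begin{equation}\label{potential}
\omega=\alpha_L+dd^c\varphi,\qquad |\varphi|\leq \mathrm{const}\cdot\log\bigl(2+\bigl|\log|s_D|\bigr|\bigr),
\end{equation}
with $\varphi$ smooth on $Y$. In particular, the pullback of $\omega$ to a disc not contained in $D$ has locally finite mass and no atoms.

\subsection{Flat subbundles}
The length of a path is the integral of the Hilbert--Schmidt norm of $\theta$. Flat transport along a path of length $\ell$ has operator norm at most $e^{2\ell}$.

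Pull the variation back to a Riemann surface and write $\theta=\Theta\,dz$. A flat section $v$ satisfies
\[ \partial_z|v|^2=-2\langle\Theta v,v\rangle,\qquad \partial_z\partial_{\bar z}|v|^2=2|\Theta v|^2+2|\Theta^*v|^2 . \]
Let $W$ be a local flat subbundle, $\pi_W$ the orthogonal projection onto it, and $\|W\|$ the norm of a flat generator of $\det W$. Applying these formulas to that generator gives
\begin{equation}\label{flat}
\bigl|d\log\|W\|\bigr|\leq C|\Theta|,\qquad
dd^c\log\|W\|=\omega_W:=\tfrac{i}{2\pi}\bigl|[\Theta,\pi_W]\bigr|^2dz\wedge d\bar z .
\end{equation}
Flatness of $W$ also gives $|\nabla^u\pi_W|\leq C|[\Theta,\pi_W]|$. A nilpotent matrix commuting with all the projections of a full flag is diagonal, hence zero. By compactness, every flat full flag $(W_k)$ therefore satisfies
\begin{equation}\label{fullflag}
\textstyle\sum_k\omega_{W_k}\geq c\,\omega .
\end{equation}

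\subsection{Level structures and short loops}
Bounding integral traces by lengths goes back to Deligne \cite{Del}.

\begin{lem}\label{level}
Let $J\geq1$. Suppose that $\tr(a^Jb^Ja^{-J}b^{-J})\equiv r \pmod n$ for all $a,b$ in the monodromy group. Then $(A_R)$ holds whenever $2r\,e^{8JNR}<n$, where $N=(1+r^{2J})^2$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of monodromies of loops of length at most $R$ at $y$, and let $\Lambda$ be the group it generates. Put $\tau(a,b)=\tr(a^Jb^Ja^{-J}b^{-J})-r$. For $a,b\in\Sigma^N$ we have $|\tau(a,b)|\leq2r\,e^{8JNR}<n$, so $\tau(a,b)=0$.

In each variable, $\tau$ is a linear form in the matrix entries of a representation $\rho$ of dimension $1+r^{2J}$. The spans of the sets $\rho(\Sigma^k)$ increase with $k$, and are stationary from $k=N$ on. Hence $\tau$ vanishes on $\Lambda\times\Lambda$, and so on $G\times G$, where $G$ is the Zariski closure of $\Lambda$.

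If $\Lambda$ is not virtually solvable, then $G$ contains a non-trivial homomorphic image of $\mathrm{SU}(2)$. In this compact group every element is a $J$-th power, and only the identity has trace $r$. The group would then be abelian, which is absurd.
\end{proof}

\section{Areas of curves and discs}

We use the following theorem of Lee--Sidiropoulos \cite{LS}; see also \cite[Theorem 2(3)]{AGGNT}. \emph{Let a finite graph with positive edge lengths be embedded in a surface of genus $g$, and let $\Delta>0$. There is a random partition of its vertices into sets of diameter at most $\Delta$ which separates the ends of each edge of length $l$ with probability $O(\log(g+2)\,l/\Delta)$.}

\begin{prop}\label{hardy}
There is $C_0=C_0(r)$ with the following property. Let $S$ be an open subset of a compact Riemann surface of genus $g$, and let $f:S\to\bar Y$ be holomorphic with $f^{-1}(D)$ discrete. If $(A_R)$ holds with $R\geq C_0\log(g+2)$, then every compactly supported Lipschitz function $\chi$ on $S$ satisfies
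\[ \int_S\chi^2f^*\omega\leq C_0\int_Sd\chi\wedge d^c\chi . \]
\end{prop}

\begin{proof}
Points have zero capacity, so by Fatou's lemma we may remove a discrete set from $S$. Thus we may assume that $f(S)\subset Y$, and that a holomorphic function $z$ is a local coordinate everywhere on $S$. Give $S$ the metric $\lambda|dz|$, where $\lambda=|\Theta|+\epsilon$.

Pull back a fine square grid by $z$. This covers the support of $\chi$ by finitely many small squares, on each of which $\lambda$ varies by a factor at most $2$. Apply the theorem above to the graph formed by their sides, with $\Delta=R/4$. For a set $a$ of vertices, let $p_a(v)$ be the probability that the part containing $v$ equals $a$. Extend $p_a$ bilinearly over the squares. Then
\[ p_a\geq0,\qquad\sum_ap_a=1,\qquad\sum_a|dp_a|\leq C\,\frac{\log(g+2)}{R}\,\lambda, \]
and each $p_a$ is supported in an open ball $B_a$ of radius $R/3$.

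The fundamental group of $B_a$ is generated by loops of length at most $R$. Its monodromy is thus virtually solvable, and preserves a probability measure on the variety of full flags in a fibre. Average $\sum_kd^c\log\|W_k\|$ with respect to this measure. We obtain a single-valued $1$-form $\alpha_a$ on $B_a$, with $|\alpha_a|\leq C|\Theta|$ and $d\alpha_a\geq c\,f^*\omega$ by \eqref{flat} and \eqref{fullflag}. By Stokes' formula,
\[ c\int\chi^2f^*\omega\leq\sum_a\int\chi^2p_a\,d\alpha_a\leq C\int\Bigl(|\chi||d\chi|+\frac{\log(g+2)}{R}\chi^2\lambda\Bigr)|\Theta| , \]
where the last integral is taken with respect to the Euclidean area of $z$. Let $\epsilon\to0$. If $C_0$ is large, the second term is absorbed by the left-hand side. We conclude by Cauchy--Schwarz.
\end{proof}

\begin{cor}\label{area}
Assume $(A_R)$ with $R\geq C_0\log2$.
\begin{enumerate}
\item A curve in $Y$ on which $\omega$ does not vanish identically has geometric genus $g>e^{R/C_0}-2$.
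\item Every holomorphic $f:\bD\to\bar Y$ with $f(0)\in Y$ satisfies $\int_{\bD_t}f^*\omega\leq C/\log(1/t)$ for $0<t<1$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $\chi=1$ on the smooth projective model. For (2), take a logarithmic cutoff equal to $1$ on $\bD_t$.
\end{proof}

\section{Heights of discs}

A disc of small area may have large height if it contains long thin necks. We show that the contribution of these necks is a coboundary, up to a bounded error.

\subsection{The canonical flag}
View $\cL_{\bZ,y}\otimes\bZ[i]$ as a hermitian lattice for the Hodge metric. Its determinant has constant norm, which we normalize to be $1$. Let $d_k(y)$ be the minimum of $\log\|W\|$ over its saturated sublattices $W$ of rank $k$, so that $d_0=d_r=0$. The canonical polygon is the greatest convex minorant of $k\mapsto d_k$. Let $\gamma_k\geq0$ be its increase in slope at $k$. We recall two facts from reduction theory \cite{Gra}.
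\begin{enumerate}
\item If $\gamma_k>0$, the minimum $d_k$ is attained by a unique sublattice $W_k$. These sublattices form a flag.
\item Let $W\subset W'$ be members of this flag, allowing $0$ and the whole lattice. Suppose that the slopes of $W'/W$ lie in an interval of length $s$. Then every endomorphism $B$ of the lattice with $\|B\|<e^{-s}$ maps $W'$ into $W$.
\end{enumerate}
The second fact is the slope inequality, applied to the map from $W'$ to the quotient by $W$.

The functions $d_k$ and $\gamma_k$ are $C$-Lipschitz for our length. By uniqueness, $W_k$ is a flat subbundle on $\{\gamma_k>0\}$. On a Riemann surface mapping to $Y$, put
\[ \omega_\gamma=\sum_{k\,:\,\gamma_k\geq\gamma}\omega_{W_k}\qquad(\gamma\geq4r). \]

\begin{lem}\label{margulis}
There are a continuous function $\Psi\leq0$ on $Y$ and a constant $C_1=C_1(r)$ such that, on every Riemann surface mapping to $Y$ and for every $\gamma\geq4r$,
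\[ dd^c\Psi\geq\tfrac\gamma2\,\omega_\gamma-C_1\omega . \]
\end{lem}

\begin{proof}
For $b=(b_0,\dots,b_r)$ with $b_0=b_r=0$, let $\mu_1\leq\dots\leq\mu_r$ be the slopes of its greatest convex minorant, and put $F(b)=-\frac12\sum\mu_i^2$. The vector $\mu$ is the Euclidean projection of $(b_i-b_{i-1})_i$ onto the cone of non-decreasing sequences. Hence $F$ has $C$-Lipschitz gradient, and $\partial F/\partial b_k=\mu_{k+1}-\mu_k\geq0$.

Define $\Psi=F(b)$ with $b_k=d_k+k(r-k)$. The function $j\mapsto j(r-j)$ lies below its tangent at $k$ by $(j-k)^2$, a quantity between $|j-k|$ and $r|j-k|$. This has two consequences. If $b$ touches its minorant at $k$, with $0<k<r$, then $\gamma_k\geq2$. If $\gamma_k\geq4r$, then $b$ touches its minorant at $k$, and $\mu_{k+1}-\mu_k\geq\gamma_k-2r\geq\gamma_k/2$.

Near a given point, $F(b)$ depends only on the $b_k$ at the contact indices of that point. For these indices $d_k=\log\|W_k\|$ is smooth. The lemma follows from the chain rule and \eqref{flat}.
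\end{proof}

\subsection{Holonomy along short loops}

\begin{lem}\label{holonomy}
Let $\gamma\geq4r$. There are $\epsilon=\epsilon(r,\gamma)>0$ and, on every Riemann surface mapping to $Y$, a locally Lipschitz real $1$-form $\beta$ such that:
\begin{enumerate}
\item $|d\beta|\leq C\sqrt{\omega\cdot\omega_\gamma}$ almost everywhere, as densities;
\item along every loop of length $\ell\leq\epsilon$, the $\nu$-th power of the holonomy of $L$ is $\exp\bigl(2\pi i\nu\oint\beta+O(\ell^2)\bigr)$.
\end{enumerate}
The constants in \textup{(1)} and \textup{(2)} do not depend on $\gamma$.
\end{lem}

\begin{proof}
Let $Z$ act on $E^p$ by $p$. For $I\subset\{1,\dots,r-1\}$, work on the open set where $\gamma_k>0$ for all $k\in I$. Let $q_1,q_2,\dots$ be the orthogonal projections onto the successive graded pieces of the flag $(W_k)_{k\in I}$. Put
\[ \Lambda_I(A)=\sum_{a,b}\mathrm{sign}(a-b)\,q_aAq_b,\qquad \beta_I=\frac1{2\pi i}\tr\bigl(Z\,\Lambda_I(\theta+\theta^*)\bigr). \]
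With $\chi_k=\min(1,\max(0,\gamma_k-\gamma))$, define
\[ p_I=\prod_{k\in I}\chi_k\prod_{k\notin I}(1-\chi_k),\qquad\beta=\sum_Ip_I\beta_I . \]
Then $\sum p_I=1$ and $|dp_I|\leq C|\Theta|$. Both $|\beta_I|$ and $|\nabla^uq_a|$ are at most $C\sum_{k\in I}|[\Theta,\pi_{W_k}]|$. Since $\nabla^uZ=0$ and $d^{\nabla^u}(\theta+\theta^*)=0$, this proves (1).

Now take a loop of small length $\ell$. Its monodromy is an integral matrix with eigenvalues of modulus at most $e^{2\ell}$. Only finitely many characteristic polynomials can occur. So for small $\epsilon$ the eigenvalues have modulus at most $1$, and they are roots of unity by Kronecker's theorem. The $\nu$-th power of the monodromy is therefore $1+B$, with $B$ integral and nilpotent. It is within $O(\ell)$ of a unitary matrix. Writing $B$ in strictly triangular form in an orthonormal basis, we get first $\|B\|^2=O(\ell)$, then $\|B+B^*\|=O(\ell)$, and so $\|B\|=O(\ell)$.

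Suppose that $p_I$ is non-zero somewhere on the loop. For small $\epsilon$, the flag indexed by $I$ is defined along the whole loop, and the slopes of each graded piece lie in an interval of length $r(\gamma+2)$. By the second fact above, if $\epsilon$ is small in terms of $\gamma$, then $q_aBq_b=0$ for $a\geq b$.

Traverse the loop $\nu$ times, using a unitary frame parallel for $\nabla^u$. Let $1+u$ be the holonomy of $\nabla^u$, and let $\Sigma$ be the integral of $\theta+\theta^*$ in this frame. Then $\Sigma$ is hermitian, $\Sigma=O(\ell)$, and
\[ 1+B=(1+u)\bigl(1-\Sigma+O(\ell^2)\bigr). \]
Thus $u=B+\Sigma+O(\ell^2)$, and $u+u^*=O(\ell^2)$ by unitarity. Comparing blocks gives $u=\Lambda_I(\Sigma)+O(\ell^2)$. The holonomy of $L$ along the iterated loop is $\exp(\tr(Zu)+O(\ell^2))$. Finally, $q_a$ and $p_I$ vary by $O(\ell)$ along the loop, so that $\tr(Zu)=2\pi i\nu\oint\beta+O(\ell^2)$.
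\end{proof}

\subsection{The height bound}

\begin{prop}\label{height}
There are $t_0\in(0,1)$ and $a,H>0$, depending only on $r$, with the following property. If $(A_R)$ holds with $R\geq C_0\log2$, then every holomorphic $f:\bD\to\bar Y$ with $f(0)\in Y$ satisfies
\[ T_\omega(f,t_0)\leq H+a\bigl(\av{\Psi\circ f}_{t_0}-\Psi(f(0))\bigr). \]
\end{prop}

\begin{proof}
Let $A(t)$ and $A_\gamma(t)$ be the integrals of $\omega$ and $\omega_\gamma$ over $\bD_t$, and let $\ell(t)$ be the length of the circle $|z|=t$. By Corollary \ref{area}, we can choose $t_0=t_0(r,\gamma)$ so that $A(t_0)\leq\epsilon$, where $\epsilon$ is given by Lemma \ref{holonomy} and may be decreased. We claim that for almost all $t\leq t_0$,
\begin{equation}\label{neck}
A(t)\leq C_2A_\gamma(t)+C_3\,\ell(t)^2,
\end{equation}
with $C_2=C_2(r)$ and $C_3=C_3(r,\gamma)$.

This is clear if $\ell(t)>\epsilon$. Otherwise, remove from $\bD_t$ small discs around the finitely many points of $f^{-1}(D)$. Since the area is finite, we can choose them with radii and boundary lengths tending to zero. The product of the holonomies of $L$ along the boundary of the remaining domain is $\exp(2\pi i\int\omega)$. By Lemma \ref{holonomy}(2) and Stokes' formula, in the limit
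\[ \nu\int_{\bD_t}(\omega-d\beta)\in\bZ+O(\ell(t)^2). \]
The left-hand side is $O(\epsilon)$, so the integer vanishes. Lemma \ref{holonomy}(1) gives $A\leq C\sqrt{AA_\gamma}+C\ell^2$, which proves \eqref{neck}.

Now fix $\gamma=\max(4r,4C_1C_2)$. Write $T=2\int_0^{t_0}A(t)\,dt/t$ and $T_\gamma=2\int_0^{t_0}A_\gamma(t)\,dt/t$. Thus $T=T_\omega(f,t_0)$, which is finite since $f(0)\in Y$. By Cauchy--Schwarz, $\ell(t)^2\leq2\pi^2tA'(t)$, so \eqref{neck} gives $T\leq C_2T_\gamma+C$.

As $\Psi\leq0$, the inequality of Lemma \ref{margulis} extends across $f^{-1}(D)$, by removal of singularities for subharmonic functions. Jensen's formula gives
\[ \tfrac\gamma2T_\gamma\leq C_1T+\av{\Psi\circ f}_{t_0}-\Psi(f(0)). \]
The two inequalities imply the proposition, with $a=4C_2/\gamma$.
\end{proof}

\section{A maximum principle on spaces of discs}

\subsection{Statement}
Fix a projective manifold $M$ of dimension $m$, a hermitian metric $h$ on $M$ and a point $x$. We identify a $(1,1)$-form $\frac i{2\pi}\sum\alpha_{j\bar k}dz_j\wedge d\bar z_k$ with the hermitian form $\alpha(\xi)=\sum\alpha_{j\bar k}\xi_j\bar\xi_k$. Let $\cH$ be the set of smooth maps $f:\bar\bD\to M$ which are holomorphic in $\bD$ and satisfy $f(0)=x$. We use three known facts.
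\begin{enumerate}
\item[(F1)] If $f:\bar\bD\to M$ is continuous and holomorphic in $\bD$, then its graph has a neighbourhood in $\bC\times M$ which is biholomorphic, over $\bC$, to an open subset of $\bC\times\bC^m$ \cite[Theorem 1.2]{For}.
\item[(F2)] For $f\in\cH$, the bundle $f^*T_M$ has a holomorphic frame $e=(e_1,\dots,e_m)$ which is smooth on $\bar\bD$ and $h$-orthonormal on the unit circle. This is the Wiener--Masani factorization; see \cite{Don}.
\item[(F3)] A holomorphic map from a disc of centre $z$ and radius $\rho$ to $M$, whose area $A$ is below a fixed threshold, satisfies $|f'(z)|^2\leq \mathrm{const}\cdot A/\rho^2$ \cite[Lemma 4.3.1]{MS}.
\end{enumerate}

\begin{prop}\label{maxprinciple}
Let $\alpha,\alpha'$ be smooth closed real $(1,1)$-forms on $M$, and let $0<t<1$. Suppose that $\cJ(f)=T_{\alpha'}(f,t)-T_\alpha(f,1)$ is bounded above on $\cH$. Then for every $\epsilon>0$ there is $f\in\cH$ with $\cJ(f)\geq\sup\cJ-\epsilon$ and
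\[ t^2\Bigl\langle\sum_i\alpha'(e_i)\Bigr\rangle_t\leq\av{\tr_h\alpha\circ f}_1+\epsilon . \]
\end{prop}

In the rest of this section, constants may depend on $M,h,\alpha,\alpha',t$ and on a fixed K\"ahler form $\omega_0$.

By (F1), each $\xi_i=ze_i$ is the derivative at $s=0$ of a holomorphic family $f_{i,s}$ in $\cH$. For a functional $\mathcal F$, put $\Box\mathcal F=\sum_i\partial_s\partial_{\bar s}\mathcal F(f_{i,s})|_{s=0}$. The estimates below hold for every choice of these families. For a closed form $\alpha$ and a family with derivative $\xi$, we have
\begin{equation}\label{second}
\partial_s\partial_{\bar s}\,f_s^*\alpha=dd^c\bigl(\alpha(\xi)\bigr),
\end{equation}
as one sees using local potentials. By Jensen's formula, the inequality in the proposition says that $\Box\cJ(f)\leq\epsilon$.

\subsection{Three penalties}
Put $d(z)=1-|z|^2$, and let $\cG(z,z')=\log|(1-\bar zz')/(z-z')|^2$ be the Green function. For $f\in\cH$, let $u\leq0$ be the solution of $dd^cu=f^*\omega_0$ which vanishes on the circle. Define
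\[ a(f)=\int_\bD f^*\omega_0,\qquad\cE(f)=\int_\bD(-u)f^*\omega_0,\qquad b(f)=\int_\bD d^{-1/2}f^*\omega_0 . \]
The second penalty prevents bubbling, and the third gives regularity at the boundary. Integrals of functions over $\bD$ are taken for the Lebesgue measure.

\begin{lem}\label{first}
We have $\Box(a+\cE)\leq C(1+a)$.
\end{lem}

\begin{proof}
If $\sigma$ is a constant linear combination of the $e_i$, then $\log|\sigma|_h^2+Cu$ is subharmonic, because $h$ has bounded curvature. The same holds for the dual frame. By the maximum principle, the Gram matrix $G$ of $e$ for $h$ satisfies
\begin{equation}\label{gram}
e^{Cu}\leq G\leq e^{-Cu}.
\end{equation}
Let $q=(\tr_h\omega_0)\circ f$. Then $\sum\omega_0(e_i)\geq e^{Cu}q$, with equality on the circle. So the outward derivatives on the circle satisfy $\partial_\rho\sum\omega_0(e_i)\leq C\partial_\rho u+\partial_\rho q$. By Green's formula, $\av{\partial_\rho u}_1=2a$ and $\av{\partial_\rho q}_1\leq Ca$. Hence by \eqref{second}
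\[ \Box a=\tfrac12\Bigl\langle\partial_\rho\sum\omega_0(ze_i)\Bigr\rangle_1\leq C(1+a). \]

For $\cE$, consider one family with derivative $\xi$. Let $\phi_{z\bar z},\phi_{s\bar z},\phi_{s\bar s}$ be the coefficients of the pullback of $\omega_0$ to the $(z,s)$-space. Since $\pi\cE=-\int u\,u_{z\bar z}$, integration by parts gives
\[ \pi\,\partial_s\partial_{\bar s}\cE=2\int|u_{s\bar z}|^2-2\int u_{s\bar s}\,\phi_{z\bar z}. \]
As $\omega_0$ is closed, $\phi_{s\bar z}-u_{s\bar z}$ is antiholomorphic in $z$, and $\phi_{s\bar s}-u_{s\bar s}$ is harmonic in $z$ with boundary values $\omega_0(\xi)$. Since $u_s$ vanishes on the circle, $u_{s\bar z}$ is orthogonal to the antiholomorphic functions. Therefore
\[ \int|u_{s\bar z}|^2\leq\int|\phi_{s\bar z}|^2\leq\int\phi_{s\bar s}\phi_{z\bar z}. \]
It follows that $\partial_s\partial_{\bar s}\cE\leq2a\cdot\sup_{|z|=1}\omega_0(\xi)\leq Ca$.
\end{proof}

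\begin{lem}\label{secondpen}
Suppose that $a+\cE\leq B$. Let $\nabla$ be the Chern connection of $h$. Then
\[ d\,|f'|+|u|+|e|\leq C_B,\qquad\int d^{-1/2}|\nabla e|^2\leq C_B\,b,\qquad\Box b\leq C_B(1+b). \]
\end{lem}

\begin{proof}
We have $\cE=\iint\cG\,f^*\omega_0\,f^*\omega_0$. For small $\rho$, this shows that the square of the area of $\bD_\rho$ is at most $CB/\log(1/\rho)$. By (F3), $|f'(0)|\leq C_B$. Both $a$ and $\cE$ are invariant under automorphisms of $\bD$, and the argument does not use the value $f(0)$, so $d\,|f'|\leq C_B$. Together with $a\leq B$, this bounds $u(0)$, and then $u$ everywhere by the same invariance. Now \eqref{gram} bounds $e$.

Put $v=\tr\,G-\log\det G-m$. By \eqref{gram}, $0\leq v\leq C_Bu^2$, so $v$ vanishes to second order on the circle. Moreover $v_{z\bar z}\geq|\nabla e|^2-C_B|f'|^2$. Two integrations by parts give
\[ \int d^{-1/2}|\nabla e|^2\leq C_B\,b+C_B\int u^2d^{-5/2}. \]
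By Cauchy--Schwarz, $u(z)^2\leq a\int\cG(z,\cdot)^2f^*\omega_0$. Changing variables by an automorphism sending $0$ to $z'$ shows that $\int\cG(\cdot,z')^2d^{-5/2}\leq C\,d(z')^{-1/2}$. Thus $\int u^2d^{-5/2}\leq Cab$, which proves the second estimate. By \eqref{second}, $\Box b\leq C_B\int d^{-1/2}(1+|f'|^2+|\nabla e|^2)$, and the third estimate follows.
\end{proof}

\subsection{Proof of Proposition \ref{maxprinciple}}
For $\eta,\eta'>0$ let $\cJ'=\cJ-\eta(a+\cE)-\eta'b$. Write $S(\eta,\eta')$ for its supremum. Since the penalties are finite on $\cH$, we have $S(\eta,\eta')\to S(\eta,0)$ as $\eta'\to0$, and $S(\eta,0)\to S(0,0)$ as $\eta\to0$. A maximizing sequence $f_j$ for $\cJ'$ satisfies
\begin{equation}\label{small}
\begin{split}
\limsup\eta\,(a+\cE)(f_j)&\leq S(0,0)-S(\eta,\eta'),\\
\limsup\eta'\,b(f_j)&\leq S(\eta,0)-S(\eta,\eta').
\end{split}
\end{equation}

Fix $\eta,\eta'$ for the moment. The bound on $b$, (F3) and Lemma \ref{secondpen} give $|f_j'|\leq C\,d^{-3/4}$ uniformly in $j$. A subsequence therefore converges uniformly on $\bar\bD$. Apply (F1) to the limit. In the resulting chart, $f_j$ and any one of its fields $\xi_j=ze_i$ are bounded holomorphic $\bC^m$-valued functions. By Lemma \ref{secondpen} their derivatives are bounded in $L^2(d^{-1/2})$, and hence are $O(d^{-3/4})$ pointwise.

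Use the families $f_j+s\xi_j$, which lie in $\cH$ for $|s|\leq s_0$, with $s_0$ independent of $j$. The pullback of a smooth $(1,1)$-form by such a family has a density whose $s$-derivatives of order at most three are $O(1+|f_j'|^2+|\xi_j'|^2)$. These are bounded in $L^1(d^{-1/2})$ and are $O(d^{-3/2})$ pointwise. The Green potential of $d^{-3/2}$ is bounded. So $s\mapsto\cJ'(f_j+s\xi_j)$ has uniformly bounded third derivatives. Averaging Taylor's formula over $|s|=\sigma$ gives
\[ \cJ'(f_j)+\sigma^2\,\partial_s\partial_{\bar s}\cJ'|_{s=0}-C\sigma^3\leq S(\eta,\eta'). \]
Letting $j\to\infty$ and then $\sigma\to0$, we get $\limsup\Box\cJ'(f_j)\leq0$. By Lemmas \ref{first} and \ref{secondpen},
\[ \Box\cJ(f_j)\leq C\eta\,(1+a(f_j))+C_B\,\eta'(1+b(f_j))+o(1). \]
By \eqref{small}, $B$ can be chosen depending on $\eta$ but not on $\eta'\leq1$. Take $\eta$ small, then $\eta'$ small, then $j$ large. By \eqref{small} the right-hand side is then at most $\epsilon$, and $\cJ(f_j)\geq\cJ'(f_j)\geq\sup\cJ-\epsilon$. \qed

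\section{Proof of Theorem \ref{criterion}}

\subsection{Reductions}
Put $Q=(2e/t^2)^me^{H+4}$ and fix an ample divisor $A$. It suffices to prove the following claim: \emph{if $\delta>0$ is rational and $N=K_M+\delta A$ is big, then $N-L/5Q$ is big.} Indeed, let $\delta_0\geq0$ be the infimum of such $\delta$. The claim shows that $K_M+\delta_0A-L/5Q$ is pseudoeffective. So $K_M+\delta_0A$ is big, and hence $\delta_0=0$.

We use Fujita approximation \cite[Theorem 11.4.4]{Laz}. Replace $M$ by a modification and pull back $A,L,D,\psi$. This preserves \eqref{hyp} and $\vol(N)$, and the claim descends by pushforward. We may then assume that
\[ N=P_0+E,\qquad P_0^m\geq\tfrac12\vol(N), \]
where $P_0$ is ample and $E$ is an effective $\bQ$-divisor whose support contains $D$. The class $A$ is now represented by a smooth form $\omega_A\geq0$. The class $P=P_0+L$ is ample, and we will show that
\begin{equation}\label{goal}
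P^m\leq2Q\,\vol(N).
\end{equation}
This gives $mP_0^{m-1}\cdot L\leq P^m\leq4QP_0^m$. The claim then follows from Siu's inequality \cite[Theorem 2.2.15]{Laz}, by which $P_0-cL$ is big whenever $P_0^m>mc\,P_0^{m-1}\cdot L$.

\subsection{Smooth supersolutions}
Fix a K\"ahler form $\omega_0$, and put $\Omega_0=\omega_0^m$ and $\alpha_0=dd^c\log\Omega_0+\delta\omega_A\in c_1(N)$. Choose $\rho=\log|s_E|^2$ so that $\alpha_0+dd^c\rho-[E]$ is a K\"ahler form.

\begin{lem}\label{super}
There are smooth functions $\phi_j$, decreasing almost everywhere to a quasi-plurisubharmonic function $\phi\leq\phi_j$, and hermitian metrics $h_j$, such that:
\begin{enumerate}
\item $\tr_{h_j}(\alpha_0+dd^c\phi_j)+\log\bigl(h_j^m/e^{\phi_j}\Omega_0\bigr)\leq m$;
\item $S=\alpha_0+dd^c\phi\geq0$, and $\int e^\phi\Omega_0\leq\vol(N)$;
\item $\phi-(1-\epsilon)\rho$ is bounded below for some $\epsilon>0$.
\end{enumerate}
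\end{lem}

\begin{proof}
Let $l_j(\lambda)=\min_{1/j\leq y\leq j}(y\lambda-\log y-1)$. By convolution, choose a smooth concave function $F_j$ with $1/j\leq F_j'\leq j$ and $l_j+2^{-j}\leq F_j\leq l_j+2^{1-j}$. Then $F_{j+1}\leq F_j$, and $F_j\geq\log$ on $(0,\infty)$. Consider the equation
\[ \sum_iF_j(\lambda_i)=\phi_j, \]
where the $\lambda_i$ are the eigenvalues of $\alpha_0+dd^c\phi_j$ with respect to $\omega_0$. It is concave and uniformly elliptic. By the maximum principle, the Evans--Krylov estimates \cite[Chapters 6 and 8]{CC} and the continuity method, it has a unique smooth solution. The maximum principle also gives $\phi_{j+1}\leq\phi_j$.

Define $h_j$ by applying the function $1/F_j'$ to the hermitian endomorphism $\alpha_0+dd^c\phi_j$. The tangent line to $F_j$ at $\lambda$ lies above the logarithm at the point $1/F_j'(\lambda)$. This says that $\lambda F_j'(\lambda)-\log F_j'(\lambda)-1\leq F_j(\lambda)$, and gives (1).

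For small $\epsilon$, the form $\alpha_0+(1-\epsilon)dd^c\rho$ is at least $c\,\omega_0$ outside $E$, for some $c>0$. At a minimum of $\phi_j-(1-\epsilon)\rho$ we thus have $\phi_j\geq m\log c$. This bounds $\phi_j-(1-\epsilon)\rho$ below uniformly in $j$. In particular the $\phi_j$ converge in $L^1$, to a function $\phi$ satisfying (3).

For any fixed hermitian metric $h$ and large $j$, the definition of $l_j$ and Hadamard's inequality give
\[ \phi_j\leq\tr_h(\alpha_0+dd^c\phi_j)+\log(h^m/\Omega_0)-m+m2^{1-j}. \]
Hence $\phi\leq\tr_hS+\log(h^m/\Omega_0)-m$ as distributions. Rescaling $h$ shows that $S\geq0$, and we take for $\phi$ its quasi-plurisubharmonic representative. Minimizing over a countable dense set of metrics $h$ shows that the absolutely continuous part of $S$ satisfies $S_{ac}^m\geq e^\phi\Omega_0$ almost everywhere. Finally, $\int S_{ac}^m\leq\vol(N)$ by Boucksom's theorem \cite[Theorem 1.2]{Bou}.
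\end{proof}

\subsection{End of the proof}
Choose $j_0$ with $\int e^{\phi_{j_0}}\Omega_0\leq2\vol(N)$. By Yau's theorem there is a K\"ahler form $\omega_P\in c_1(P)$ with $\omega_P^m=q\,e^{\phi_{j_0}}\Omega_0$ for a constant $q$. As $P^m\leq2q\,\vol(N)$, it remains to show that $q\leq Q$.

Write $\omega_P+[E]=\alpha_0+\alpha_L+dd^c\chi$, with $\chi-\rho$ smooth. The function $w=\chi-\phi-\psi$ is lower semicontinuous outside $E$. It is bounded above, by Lemma \ref{super}(3) and the hypothesis on $\psi$. We can therefore choose $x\notin E$ with $w(x)>\sup w-1$ and $\phi_j(x)\to\phi(x)$. For discs $f$ centred at $x$, Jensen's formula and \eqref{hyp} give
\begin{equation}\label{inner}
T_{\omega_P}(f,t)\leq T_S(f,t)+H+\av{w\circ f}_t-w(x)\leq T_S(f,t)+H+1 .
\end{equation}
Here $T_S(f,s)=T_{\alpha_0}(f,s)+\av{\phi\circ f}_s-\phi(x)$ is non-negative and non-decreasing in $s$.

Fix $j\geq j_0$ with $\phi_j(x)\leq\phi(x)+1$. Put $h=h_j$, $\Omega=e^{\phi_j}\Omega_0$ and $\alpha=\alpha_0+dd^c\phi_j$. Since $\phi_j\geq\phi$,
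\begin{equation}\label{outer}
T_\alpha(f,s)\geq T_S(f,t)-1\geq-1\qquad(t\leq s\leq1).
\end{equation}
By \eqref{inner} and \eqref{outer},
\[ \cJ(f):=T_{\omega_P}(f,t)-2T_\alpha(f,1)\leq H+2-T_\alpha(f,1)\leq H+3 . \]
The constant disc has $\cJ=0$. Proposition \ref{maxprinciple} provides $f\in\cH$ with $\cJ(f)\geq-1$, so that $T_\alpha(f,1)\leq H+3$, and with
\begin{equation}\label{trace}
t^2\Bigl\langle\sum_i\omega_P(e_i)\Bigr\rangle_t\leq2\tau+1,\qquad\text{where }\tau=\av{\tr_h\alpha\circ f}_1 .
\end{equation}

Regard volume forms as hermitian metrics on $\det T_M$, normalized so that $h^m(e)$ is the Gram determinant of $e$ for $h$. This determinant is $1$ on the unit circle, so Lemma \ref{super}(1) gives $\av{\log\Omega(e)}_1\geq\tau-m$. Next, $dd^c\log\Omega(e)=f^*(\alpha-\delta\omega_A)\leq f^*\alpha$. Hence
\[ \av{\log\Omega(e)}_1-\av{\log\Omega(e)}_t\leq T_\alpha(f,1)-T_\alpha(f,t)\leq H+4 . \]
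Since $\omega_P^m\geq q\,\Omega$, the arithmetic-geometric mean inequality and \eqref{trace} give
\[ mt^2\exp\Bigl(\frac{\log q+\tau-m-H-4}{m}\Bigr)\leq2\tau+1\leq2m\,e^{\tau/m}. \]
Thus $q\leq Q$. This proves \eqref{goal} and the theorem. \qed

\section{Proof of Theorems \ref{main} and \ref{arakelov} and of Corollary \ref{lie}}

\begin{proof}[Proof of Theorem \ref{arakelov}]
Take $R_0=C_0\log2$. By Proposition \ref{height} and \eqref{potential}, the function $\psi=\varphi-a\Psi\geq\varphi$ satisfies the hypotheses of Theorem \ref{criterion}, with $t$ and $H$ depending only on $r$. Since $m\leq r^2$, we get $\bar L\leq C\cdot K_{\bar Y}$. In particular $\vol(Y)\geq C^{-m}\bar L^m>0$.

By \cite{EKL}, the nef and big line bundle $\nu\bar L$ has Seshadri constant at least $1/m$ at a very general point. So the linear system $|K_{\bar Y}+(2m^2+1)\nu\bar L|$ maps $\bar Y$ birationally onto its image \cite[Proposition 5.1.19]{Laz}. The degree $\delta$ of this image is at most the volume of that divisor, hence at most $C\,\vol(Y)$. A general linear section of dimension one has geometric genus at most $\delta^2$, and is birational to a curve in $Y$ on which $\omega$ is not identically zero. Corollary \ref{area}(1) gives $e^{R/C_0}<\delta^2+2\leq3\delta^2$. Therefore $\vol(Y)\geq c\,e^{R/2C_0}$.
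\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replace $Y$ by a smooth quasi-projective dense open subset, and compactify it by a simple normal crossing divisor. The period map of $Y$ is generically immersive. The monodromy is triangular modulo $n$, so commutators have trace congruent to $r$. By Lemma \ref{level} with $J=1$, condition $(A_R)$ holds with $R=(\log n)/16N$ as soon as $n>4r^2$. We conclude by Theorem \ref{arakelov}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lie}]
Suppose that the monodromy group modulo $p$ has no such composition factor. By Larsen--Pink \cite[Theorem 0.2]{LP}, it has a normal subgroup, of index bounded in terms of $r$, whose commutator subgroup is a $p$-group. Elements of $p$-power order are unipotent modulo $p$. So Lemma \ref{level} applies with $n=p$ and some $J=J(r)$. Theorem \ref{arakelov} then gives $\vol(Y)>v$ for $p$ large in terms of $r$ and $v$.
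\end{proof}

\section{Applications and examples}

\subsection{Families of abelian and Calabi--Yau varieties}
Applying Theorem \ref{arakelov} and Lemma \ref{level} to the cohomology in degree one gives the following statement.

\begin{cor}
For every $g$ there are $n_0,c,\kappa>0$ with the following property. Let $\mathcal A\to Y$ be a polarized abelian scheme of relative dimension $g$ and maximal variation over a smooth connected variety of positive dimension. Suppose that $n\geq n_0$, and that $\mathcal A[n]$ has a filtration by subgroup schemes whose successive quotients are cyclic of order $n$. Then $Y$ is of general type and $\vol(Y)\geq c\,n^\kappa$.
\end{cor}

The same conclusion holds for maximally varying families of polarized Calabi--Yau manifolds whose middle cohomology, taken modulo torsion, has a monodromy-invariant full flag modulo $n$. The constants then depend only on the middle Betti number.

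\subsection{Optimality}\label{examples}

\begin{ex}
The threshold in Theorem \ref{main} must depend on $r$. For a prime $p\geq5$, consider the curves $y^p=x(x-1)(x-\lambda)$ over $X=\bP^1-\{0,1,\infty\}$. They have genus $p-1$ and vary in moduli, so the period map has discrete fibres. The monodromy on $H_1$ commutes with the action of $\bZ[\zeta_p]$. The $(1-\zeta_p)$-torsion of the Jacobian is generated by differences of ramification points \cite{PS}, so the monodromy is trivial on $H_1/(1-\zeta_p)H_1$. It is therefore unipotent modulo $p$. Hence $X_0(p)$ contains a rational curve, and $n_0(2p-2)>p$.
\end{ex}

\begin{ex}
The triangular group cannot be replaced by a block triangular group with a block of size at least two. Indeed, take the direct sum of the Legendre variation on $\bP^1-\{0,1,\infty\}$ and a constant variation of rank $r-2$. Modulo every $n$, it has an invariant flag of the required type.
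\end{ex}

\begin{rem}
The covers $X(n)$ and $X_0(n)$ have degree at most $n^{r^2}$. The preimage of a fixed curve in $X$ thus has components of genus $O(n^{r^2})$, and the lower bound in Theorem \ref{main} cannot be superpolynomial.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AGGNT} I. Abraham, C. Gavoille, A. Gupta, O. Neiman, K. Talwar, \emph{Cops, robbers, and threatening skeletons: padded decomposition for minor-free graphs}, arXiv:1311.3048.

\bibitem{BT} B. Bakker, J. Tsimerman, \emph{The geometric torsion conjecture for abelian varieties with real multiplication}, J. Differential Geom. 109 (2018).

\bibitem{BLR} P. Biswal, J. R. Lee, S. Rao, \emph{Eigenvalue bounds, spectral partitioning, and metrical deformations via flows}, J. ACM 57 (2010).

\bibitem{Bou} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).

\bibitem{Bru20} Y. Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, arXiv:2007.12965.

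\bibitem{Bru20b} Y. Brunebarbe, \emph{A strong hyperbolicity property of locally symmetric varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{Cad} B. Cadorel, \emph{Subvarieties of quotients of bounded symmetric domains}, arXiv:1809.10978.

\bibitem{CC} L. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, AMS, 1995.

\bibitem{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

\bibitem{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. 67, 1987.

\bibitem{Den} Y. Deng, \emph{Big Picard theorems and algebraic hyperbolicity for varieties admitting a variation of Hodge structures}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).

\bibitem{Don} S. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. 8 (1992).

\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

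\bibitem{EM} A. Eskin, G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem{For} F. Forstneri\v c, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).

\bibitem{GG} Z. Gao, K. Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.

\bibitem{GP} M. Goresky, W. Pardon, \emph{Chern classes of automorphic vector bundles}, Invent. Math. 147 (2002).

\bibitem{Gra} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).

\bibitem{Gro} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem{HT} J.-M. Hwang, W.-K. To, \emph{Uniform boundedness of level structures on abelian varieties over complex function fields}, Math. Ann. 335 (2006).

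\bibitem{LP} M. Larsen, R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{LS} J. R. Lee, A. Sidiropoulos, \emph{Genus and the geometry of the cut graph}, Proc. SODA 2010.

\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang, X. Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.

\bibitem{LY} N. Looper, J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem{MS} D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS, 2012.

\bibitem{Mem} S. Memariansorkhabi, \emph{Sparsity of rational points on torsion level covers of Hilbert modular varieties}, arXiv:2609.30033.

\bibitem{Nad} A. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. 129 (1989).

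\bibitem{OAI} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026, github.com/openai/math.

\bibitem{PS} B. Poonen, E. Schaefer, \emph{Explicit descent for Jacobians of cyclic covers of the projective line}, J. Reine Angew. Math. 488 (1997).

\bibitem{QT} X. Qin, Y. Tian, \emph{Hyperbolicity, canonical ampleness, and compact complex spaces of general type}, arXiv:2611.41453.

\bibitem{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem{Zha} S. Zhang, \emph{Remark on Kobayashi's conjecture: a volume Schwarz lemma}, arXiv:2611.26524.

\end{thebibliography}

\end{document}
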